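\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\np}{\mathbf{NP}}
\newcommand{\Rainbow}{\textup{\textsc{Rainbow}}}
\newcommand{\V}[1]{\mathbf{#1}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calU}{\mathcal{U}}

\title{An Elementary Proof of the\\ Inapproximability of Rainbow Coloring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A hypergraph is \emph{rainbow $q$-colorable} if its vertices can be split into $q$ classes, each of which meets every hyperedge. Austrin, Bhangale and Potukuchi showed, by a reduction from layered Label Cover, that $2$-coloring a rainbow $(k-2\lfloor\sqrt{k}\rfloor)$-colorable $k$-uniform hypergraph is $\np$-hard.

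We give a short proof that assumes only the $\np$-hardness of graph $3$-coloring. It consists of a pigeonhole argument and one induction, and does not use the PCP theorem. It also gives more: the problem is $\np$-hard for rainbow $(k-1)$-colorable hypergraphs, for every $k\ge3$. This is the bound conjectured by Brakensiek and Guruswami.
\end{abstract}

\section{Introduction}

A hypergraph is \emph{$k$-uniform} if all its hyperedges have $k$ vertices, and \emph{$c$-colorable} if some assignment of $c$ colors to the vertices leaves no hyperedge monochromatic. A \emph{rainbow $q$-coloring} is an assignment of $q$ colors under which all $q$ colors appear in each hyperedge. Merging colors turns a rainbow $q$-coloring into a $2$-coloring, and one may ask how large $q$ has to be before the mere existence of the former helps in finding the latter.

\begin{definition}[$\Rainbow(k,q,c)$]
The input is a $k$-uniform hypergraph $H$, and the task is to tell these cases apart:
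\begin{description}
\item[Yes:] $H$ has a rainbow $q$-coloring.
\item[No:] Every assignment of $c$ colors makes some hyperedge of $H$ monochromatic.
\end{description}
\end{definition}

\subsection{Related work}

On the algorithmic side, $\Rainbow(k,k,2)$ can be solved in polynomial time \cite{McD93,GL15}. The next case, $\Rainbow(k,k-1,2)$, was raised by Austrin, Guruswami and H{\aa}stad \cite{AGH17}, and Brakensiek and Guruswami \cite{BG16} conjectured it to be $\np$-hard.

Guruswami and Lee \cite{GL15} proved hardness for $q=\lfloor k/2\rfloor$ and every constant $c$. The main theorem of Austrin, Bhangale and Potukuchi \cite{ABP20}, restated as Corollary~\ref{cor:abp} below, reaches $q=k-O(\sqrt k)$ for $c=2$. Their proof starts from weakly dense layered Label Cover, and so from the PCP and parallel repetition theorems. It then combines a non-$2$-colorable gadget, a covering lemma for set systems, a density estimate, and a randomized decoding analyzed with Tur\'an's theorem. Sandeep \cite{San21} used the same gadget in a Label Cover reduction for a related problem. Guruswami and Sandeep \cite{GS19} settled $\Rainbow(k,k-1,2)$ for $k\le6$, also from a form of Label Cover.

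Hardness of $\Rainbow(k,k-1,c)$ follows from the V label cover conjecture \cite{BG17}. By a theorem of Banakh, Barsukov and Nakajima \cite{BBN26}, it also follows from the Rich $2$-to-$1$ Conjecture. These authors further report that a recent preprint claims unconditional hardness in the hypergraph coloring regimes they survey. We have not examined that preprint, and we claim no priority for the statement of Theorem~\ref{thm:main}. Our contribution is the proof.

Barto and Kozik \cite{BK22} showed that a purely combinatorial gap theorem can replace the PCP theorem in many reductions to promise problems (see also \cite{GRS23}). They list \cite{ABP20} among the hardness proofs that their method was not known to cover.

\subsection{Our Results}

\begin{theorem}\label{thm:main}
For all integers $k>q\ge2$, $\Rainbow(k,q,2)$ is $\np$-hard.
\end{theorem}

The only result we quote in the proof is that graph $3$-colorability is $\np$-hard \cite{GJS76}. The theorem of \cite{ABP20} is a special case.

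\begin{corollary}[{\cite[Theorem 1.3 and Corollary 1.4]{ABP20}}]\label{cor:abp}
The following problems are $\np$-hard:
\begin{enumerate}
\item $\Rainbow(td+\lfloor d/2\rfloor,\ t(d-1)+1,\ 2)$, for all $t\ge1$ and $d\ge2$;
\item $\Rainbow(k,\ k-2\lfloor\sqrt k\rfloor,\ 2)$, for all $k\ge6$.
\end{enumerate}
\end{corollary}

\begin{proof}
In both cases the second parameter is at least $2$. The first parameter exceeds it, by $t-1+\lfloor d/2\rfloor\ge1$ and by $2\lfloor\sqrt k\rfloor\ge1$ respectively.
\end{proof}

The paper \cite{ABP20} also has a second, topological result, on coloring \emph{almost} rainbow colorable hypergraphs with $c$ colors. We do not address that result for $c\ge3$.

\subsection{Overview of Proof Ideas}

Given a graph $G$, we attach a long code over $[q]$ to every small set of vertices. Its coordinates are the proper $3$-colorings of that set, which we call labels. The hyperedges are the sets of at most $q+1$ strings that show all $q$ symbols at every label. Suppose that $G$ is not $3$-colorable and that the strings are colored with two colors. We must find a monochromatic hyperedge.

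We aim for a monochromatic \emph{near-cover}: $q$ strings that show all symbols except at a few noisy labels, and miss \emph{only one} symbol at each of those. One more string can then repair the noise.

A near-cover is built one string at a time. Take strings $\V x,\V x'$ of opposite colors that differ at a single label. By induction, find a monochromatic near-cover $Y$ of the symbols that $\V x$ leaves over, and another one, $Y'$, of those that $\V x'$ leaves over. If $Y$ and $Y'$ have the same color, then $\V x$ or $\V x'$ extends one of them. Otherwise, we use the fact that $G$ is not $3$-colorable to keep the noisy labels of $Y$ apart from those of $Y'$. We can then form a \emph{hybrid} string that equals $\V x$ where $Y$ is noisy and $\V x'$ where $Y'$ is noisy. Whichever color the hybrid has, it extends $Y$ or $Y'$ without adding noise on top of existing noise.

Several ingredients come from earlier work. Peeling off a pair $\V x,\V x'$, and spending extra strings to repair noise, are ideas of \cite{ABP20}. There the missing symbols can pile up at one label, and the loss of order $\sqrt k$ comes from limiting this effect. The use of small vertex sets, and the pigeonhole argument that keeps labels apart, are adapted from Barto and Kozik \cite{BK22}; Lemma~\ref{lem:sep} is a variant of their gap theorem. The final repair is a version of the familiar argument that a polymorphism cannot have many disjoint sets that constrain its value (see, e.g., \cite{GS19,Wro22}). What we add is the hybrid string, together with the use of separation at every level of the induction.

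\subsection{Organization}

Section~\ref{sec:prelims} deals with uniformity and proves the separation lemma. Section~\ref{sec:gadget} constructs near-covers. Section~\ref{sec:hardness} gives the reduction and proves Theorem~\ref{thm:main}, and Section~\ref{sec:conclusion} comments on the limits of the method.

\section{Preliminaries}\label{sec:prelims}

Write $[n]=\{1,\dots,n\}$, and let $G=(V,E)$ be a graph. A \emph{label} of a set $u\subseteq V$ is a proper $3$-coloring $u\to[3]$ of the subgraph induced by $u$, and $\Omega(u)$ is the set of labels of $u$. Any restriction of a label is again a label.

Two labels \emph{conflict} if they differ at a vertex where both are defined. Two sets of labels are \emph{separated} if each member of one conflicts with each member of the other.

\subsection{Uniformity}

It is convenient to allow hyperedges with fewer than $k$ vertices. This costs nothing.

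\begin{claim}\label{claim:uniform}
Fix $k$. From a hypergraph $H$ whose hyperedges have between $1$ and $k$ vertices, one can build in polynomial time a $k$-uniform hypergraph $H'$ with two properties. If $H$ is rainbow $q$-colorable then so is $H'$, and if $H'$ is $2$-colorable then so is $H$.
\end{claim}

\begin{proof}
Make $2k-1$ copies of each vertex. Let $k$ distinct copies form a hyperedge of $H'$ when their set of originals is a hyperedge of $H$. A rainbow coloring of $H$ passes to the copies. Given a $2$-coloring of $H'$, give each vertex of $H$ a color shared by at least $k$ of its copies. A monochromatic hyperedge of $H$ would then lift to one of $H'$.
\end{proof}

\subsection{A Separation Lemma}

The assumption that $G$ is not $3$-colorable enters the proof only through the next lemma.

\begin{lemma}[Separation]\label{lem:sep}
Let $N,C\ge1$ and $L\ge5^{(NC)^2}$ be integers, and suppose that $G$ is not $3$-colorable. Let $W\subseteq V$ and
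\[
\calU=\{u : W\subseteq u\subseteq V,\ |u\setminus W|\le L\}.
\]
For each $i\in[N]$ and $u\in\calU$, let $J_i(u)\subseteq\Omega(u)$ have size at most $C$. Then there are $u_1,\dots,u_N\in\calU$ such that $J_1(u_1),\dots,J_N(u_N)$ are pairwise separated.
\end{lemma}

\begin{proof}
The empty set is separated from everything, so we may discard each index $i$ for which some $J_i(u)$ is empty. For the other indices write $J_i(u)=\{\phi^u_{i,1},\dots,\phi^u_{i,C}\}$, allowing repetitions.

Call a family $\calA\subseteq\calU$ \emph{$\ell$-rich} if every set of at most $\ell$ vertices is contained in some member of $\calA$. Thus $\calU$ is $L$-rich. For $\ell\ge1$ we have the following pigeonhole principle.
\begin{description}
\item[(P)] Let $\calA$ be $5\ell$-rich and let $S$ be a set of at most two vertices. If the members of $\calA$ that contain $S$ are covered by at most three subfamilies, then one of these subfamilies is $\ell$-rich.
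\end{description}
Indeed, otherwise choose for each subfamily a set of at most $\ell$ vertices contained in none of its members. The union of these sets and $S$ has at most $3\ell+2\le5\ell$ vertices, yet it is contained in no member of $\calA$.

Start with $\calA_1=\dots=\calA_N=\calU$. We shrink these families in rounds, one round for each choice of indices $i<j$ and $a,b\in[C]$. Suppose that all families are $5\ell$-rich when the round begins. By (P), for every vertex $p$ there is a value $\gamma(p)\in[3]$ such that
\begin{equation}\label{eq:first}
\{u\in\calA_i : p\in u,\ \phi^u_{i,a}(p)=\gamma(p)\}
\end{equation}
is $\ell$-rich. As $G$ is not $3$-colorable, some edge $pp'$ has $\gamma(p)=\gamma(p')$. Any label defined at both $p$ and $p'$ differs from $\gamma$ at one of them. So by (P), after exchanging $p$ and $p'$ if needed, the family
\begin{equation}\label{eq:second}
\{u\in\calA_j : p\in u,\ \phi^u_{j,b}(p)\ne\gamma(p)\}
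\end{equation}
is $\ell$-rich. For this $p$, replace $\calA_i$ by \eqref{eq:first} and $\calA_j$ by \eqref{eq:second}. All families are now $\ell$-rich, and from this point on $\phi^u_{i,a}$ conflicts with $\phi^{u'}_{j,b}$ for all $u\in\calA_i$ and $u'\in\calA_j$.

There are at most $(NC)^2$ rounds, so the final families are $1$-rich and hence nonempty. Any choice of $u_i\in\calA_i$ will do.
\end{proof}

\section{Monochromatic Near-Covers}\label{sec:gadget}

Fix $q\ge2$, and put $L=5^{4q^4}$ and $K=q^2L$. With this $L$, Lemma~\ref{lem:sep} applies whenever $N\le2q$ and $C=q$.

For $u\subseteq V$ with $|u|\le K$, a \emph{string on $u$} is a function $\V x:\Omega(u)\to[q]$. Strings on different sets are regarded as different. A \emph{box of side $r$ on $u$} is a function $A$ that assigns an $r$-element set $A(\omega)\subseteq[q]$ to each $\omega\in\Omega(u)$. A string $\V x$ on $u$ \emph{lies in} $A$ if $\V x(\omega)\in A(\omega)$ for all $\omega\in\Omega(u)$.

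Strings and boxes on $u$ are evaluated at labels of larger sets by restriction, so $\V x(\omega)$ means $\V x(\omega|_u)$. A set $Y$ of strings \emph{misses} a symbol $a$ at $\omega$ if $\V y(\omega)\ne a$ for all $\V y\in Y$.

\begin{definition}[Near-cover]
Let $A$ be a box of side $r$ on $W$. A \emph{near-cover} of $A$ is a triple $(Y,U,J)$, where
\begin{itemize}
\item $U\supseteq W$ is a set of at most $qL$ vertices,
\item $Y$ is a nonempty set of at most $r$ strings, each on a subset of $U$, and
\item $J\subseteq\Omega(W)$ is a set of at most $r-1$ \emph{noisy labels},
\end{itemize}
such that at every $\omega\in\Omega(U)$ the set $Y$ misses at most one symbol of $A(\omega)$, and misses none if $\omega|_W\notin J$.
\end{definition}

Given a coloring of the strings, we call a near-cover \emph{monochromatic} if all strings in $Y$ have the same color.

\begin{lemma}\label{lem:cover}
Suppose that $G$ is not $3$-colorable, and color the strings arbitrarily with two colors. If $1\le r\le q$ and $|W|\le(q+1-r)L$, then every box $A$ of side $r$ on $W$ has a monochromatic near-cover.
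\end{lemma}

\begin{proof}
We use induction on $r$. Suppose first that all strings in $A$ have the same color, as is always the case for $r=1$. Let $\V y^j(\omega)$ be the $j$th smallest element of $A(\omega)$. Then $(\{\V y^1,\dots,\V y^r\},W,\emptyset)$ is a monochromatic near-cover.

Otherwise, walk between two strings in $A$ of different colors, changing one entry at a time. This gives strings $\V x,\V x'$ in $A$ that have different colors and differ at just one label $\alpha\in\Omega(W)$. On each $u\supseteq W$ with $|u\setminus W|\le L$, consider the two boxes
\[
\omega\mapsto A(\omega)\setminus\{\V x(\omega)\}
\qquad\text{and}\qquad
\omega\mapsto A(\omega)\setminus\{\V x'(\omega)\}
\qquad(\omega\in\Omega(u)).
\]
They have side $r-1$, and $|u|\le(q+1-(r-1))L$. By induction we can fix a monochromatic near-cover of each.

Apply Lemma~\ref{lem:sep}, with $N=2$, to the sets of noisy labels of these near-covers. We obtain sets $u,u'\supseteq W$, a monochromatic near-cover $(Y,U,J)$ of the first box on $u$, and a monochromatic near-cover $(Y',U',J')$ of the second box on $u'$, such that $J\subseteq\Omega(u)$ and $J'\subseteq\Omega(u')$ are separated.

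\begin{claim}\label{claim:hybrid}
After exchanging the primed and unprimed objects if needed, there is a string $\V z$ on a subset of $u$ that has the color of $Y$ and satisfies $\V z(\omega)=\V x(\omega)$ for every $\omega\in\Omega(u)$ with $\omega\in J$ or $\omega|_W\ne\alpha$.
\end{claim}

\begin{proof}
If $Y$ and $Y'$ have the same color, then one of $\V x,\V x'$ has that color too. By symmetry it is $\V x$, and we take $\V z=\V x$.

If they have different colors, define a string $\V z$ on the set $u\cap u'\supseteq W$ by
\[
\V z(\omega)=\begin{cases}
\V x(\omega)&\text{if $\omega$ is the restriction of a label in $J$,}\\
\V x'(\omega)&\text{otherwise.}
\end{cases}
\]
Then $\V z$ agrees with $\V x$ on $J$. It agrees with $\V x'$ on $J'$, because a label in $J$ and a label in $J'$ always have different restrictions to $u\cap u'$. At labels that do not extend $\alpha$, it agrees with both. These properties are symmetric under the exchange, and $\V z$ has the color of either $Y$ or $Y'$.
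\end{proof}

Put $J^*=\{\alpha\}\cup\{\omega|_W:\omega\in J\}$. We check that $(Y\cup\{\V z\},U,J^*)$, which is monochromatic, is a near-cover of $A$. It has at most $r$ strings and at most $r-1$ noisy labels. Let $\omega\in\Omega(U)$.
\begin{itemize}
\item If $\omega|_u\in J$, then $\V z$ supplies the symbol $\V x(\omega)$, and $Y$ misses at most one of the other symbols of $A(\omega)$. In this case $\omega|_W\in J^*$.
\item If $\omega|_u\notin J$, then $Y$ supplies every symbol of $A(\omega)$ other than $\V x(\omega)$. That last symbol is supplied by $\V z$ unless $\omega|_W=\alpha\in J^*$.
\end{itemize}
In both cases at most one symbol is missed, and none is missed unless $\omega|_W\in J^*$.
\end{proof}

\section{Hardness of \texorpdfstring{$\Rainbow(k,q,2)$}{Rainbow(k,q,2)}}\label{sec:hardness}

\subsection{Reduction}

We reduce from graph $3$-colorability. With $q$ and $K$ as in Section~\ref{sec:gadget}, the graph $G$ is mapped to the hypergraph $\calH$ of Figure~\ref{fig:reduction}.

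\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.93\textwidth}
\smallskip
\textbf{Vertices.} All strings $\V x:\Omega(u)\to[q]$, for all $u\subseteq V$ with $|u|\le K$.

\medskip
\textbf{Hyperedges.} Let $e$ be a nonempty set of at most $q+1$ strings, and let $U$ be the union of the sets that these strings are on. Then $e$ is a hyperedge if
\[
\{\V x(\omega):\V x\in e\}=[q]\qquad\text{for every }\omega\in\Omega(U).
\]
\end{minipage}}
\caption{The hypergraph $\calH$.}\label{fig:reduction}
\end{figure}

For fixed $q$ there are $O(|V|^K)$ strings, and each candidate hyperedge is tested on at most $3^{(q+1)K}$ labels. So $\calH$ can be built in polynomial time. A set with no labels needs no special treatment: it carries one string, the empty function, and conditions on its labels hold vacuously.

\subsection{Analysis}

\begin{lemma}[Completeness]\label{lem:complete}
If $G$ is $3$-colorable, then $\calH$ is rainbow $q$-colorable.
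\end{lemma}

\begin{proof}
Let $\phi$ be a proper $3$-coloring of $G$, and give each string $\V x$ the color $\V x(\phi)$. Taking $\omega=\phi|_U$ in the definition of a hyperedge shows that it receives all $q$ colors.
\end{proof}

\begin{lemma}[Soundness]\label{lem:sound}
If $G$ is not $3$-colorable, then $\calH$ is not $2$-colorable.
\end{lemma}

\begin{proof}
Color the strings with two colors. For each $u$ with $|u|\le L$, use Lemma~\ref{lem:cover} with $r=q$ to fix a monochromatic near-cover of the full box $\omega\mapsto[q]$ on $u$. Apply Lemma~\ref{lem:sep} with $W=\emptyset$ and $N=2q$, taking every $J_i(u)$ to be the set of noisy labels of this near-cover. We get $2q$ near-covers whose sets of noisy labels are pairwise separated. Some $q$ of them have the same color, say red. Call these $(Y_i,U_i,J_i)$ for $i\in[q]$, and put $U=U_1\cup\dots\cup U_q$. Then $|U|\le q^2L=K$.

We define strings $\V z^1,\dots,\V z^q$ on $U$, one label at a time. Let $\omega\in\Omega(U)$. Two conflicting labels cannot both be restrictions of $\omega$, so $\omega$ extends a label in $J_i$ for at most one $i$. Hence there is at most one pair $(i,a)\in[q]^2$ such that $Y_i$ misses $a$ at $\omega$. Let $(\V z^1(\omega),\dots,\V z^q(\omega))$ be a permutation of $[q]$, chosen so that $\V z^i(\omega)=a$ if such a pair exists.

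By construction, each $Y_i\cup\{\V z^i\}$ is a hyperedge, and so is $\{\V z^1,\dots,\V z^q\}$. If some $\V z^i$ is red, then $Y_i\cup\{\V z^i\}$ is monochromatic. If none is red, then $\{\V z^1,\dots,\V z^q\}$ is monochromatic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The hyperedges of $\calH$ have at most $q+1\le k$ vertices, so Claim~\ref{claim:uniform} turns $\calH$ into a $k$-uniform hypergraph. By Lemmas~\ref{lem:complete} and~\ref{lem:sound}, this hypergraph is a Yes instance of $\Rainbow(k,q,2)$ when $G$ is $3$-colorable, and a No instance otherwise.
\end{proof}

\section{Concluding Remarks}\label{sec:conclusion}

Since $\Rainbow(k,k,2)$ is tractable, the range of parameters in Theorem~\ref{thm:main} cannot be enlarged unless $\mathbf{P}=\np$. The exponent in the running time of the reduction is a very large function of $q$, and we have not tried to lower it.

The restriction to two colors matters in two places. In Claim~\ref{claim:hybrid}, the hybrid must share a color with one of two differently colored near-covers. At the end of Lemma~\ref{lem:sound}, strings that are not red must all have the same color. We do not know whether $\Rainbow(k,k-1,c)$ has a comparably simple hardness proof for $c\ge3$.

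\end{document}
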